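# Complete Kähler–Ricci flows are determined by their initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on any complex manifold, two Kähler–Ricci flows that are complete for positive time and have the same initial data coincide. No curvature or growth condition is imposed on the flows or on the data. The data may be an incomplete metric, or only a closed positive current. On Stein manifolds of negative holomorphic sectional curvature we deduce that complete flows correspond bijectively to closed positive (1,1)-currents with zero Lelong numbers.

## 1. Introduction

Let $M$ be a connected complex manifold of dimension $n$, and write $dd^c=i\partial\bar\partial$. A *Kähler–Ricci flow* is a smooth family of Kähler forms on $M$ satisfying
$$\partial_t\omega=-\operatorname{Ric}(\omega)=dd^c\log\det(g_{j\bar k}).\tag{1}$$
It is *complete* if every time slice is complete. A flow on $[0,T)$ is *instantaneously complete* if it is complete for $t>0$.

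Whether a complete Ricci flow is determined by its initial metric, with no curvature assumption, is a basic open problem; see the introduction of [TY2]. We solve it for the Kähler–Ricci flow in every dimension.

### Previous results

*Dimension $n=1$.* Giesen and Topping [GT] proved uniqueness of instantaneously complete flows under curvature hypotheses, which Topping [To] removed. Topping and Yin [TY1, TY2] proved existence and uniqueness from nonatomic Radon measures. Peachey and Topping [PT] showed that every complete flow arises in this way, and asked for a higher-dimensional analogue.

*Compact $M$.* Guedj and Zeriahi [GZ] constructed the flow from a current with zero Lelong numbers in a Kähler class. Di Nezza and Lu [DL] proved its uniqueness.

*Noncompact $M$, with hypotheses on the solutions.* Uniqueness is known for Ricci flows of bounded curvature (Chen–Zhu [CZ]; see also Kotschwar [Ko]) and for those with $|\mathrm{Rm}|\le C/t$ (Lee [Le1]). It is also known for Kähler–Ricci flows uniformly equivalent to a suitable reference metric (Chau–Li–Tam [CLT]).

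*Noncompact $M$, with hypotheses only on the data.* After B.-L. Chen's work in real dimensions two and three [Ch], the strongest results I know are two theorems of Huang and Peng. In [HP2] they prove short-time uniqueness of complete Ricci flows from metrics with Ricci curvature and injectivity radius bounded below. In [HP1] they prove uniqueness on $[0,s]$ of instantaneously complete solutions of (1) from a smooth metric $\omega_0$, assuming that there are a complete metric $\hat\omega$, a bounded smooth function $f$ and $\beta>0$ with
$$\operatorname{Ric}(\hat\omega)\ge-K\hat\omega,\qquad \omega_0\le C\hat\omega,\qquad \omega_0-s\operatorname{Ric}(\hat\omega)+dd^cf\ge\beta\hat\omega.\tag{2}$$
Their metrics need only be Kähler outside a compact set.

### New results

**Theorem A.** *Let $\omega(t)$ and $\tilde\omega(t)$, $0<t<T$, be complete Kähler–Ricci flows on $M$. Suppose that $\omega(t)-\tilde\omega(t)\to0$ as currents when $t\to0$, either on $M$ or on the complement of a proper analytic subset. Then $\omega(t)=\tilde\omega(t)$ for all $t\in(0,T)$.*

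*In particular, any two instantaneously complete Kähler–Ricci flows with the same initial metric agree as long as both exist.*

Thus none of the conditions (2) is needed, nor is smoothness of the data. Theorem A contains the uniqueness theorems of [To, TY2]. It also answers, for arbitrary data, the uniqueness question of Ge, Lin and Shen [GLS, Remark 3.7]. It follows from a comparison principle with no condition at infinity.

**Theorem B.** *Let $\omega(t)$, $0<t<T$, be a complete Kähler–Ricci flow. Let $\phi\in C^\infty(M\times(0,T))$ satisfy*
$$\omega+dd^c\phi>0,\qquad \partial_t\phi\le\log\frac{(\omega+dd^c\phi)^n}{\omega^n}.$$
*If $\phi(t)$ converges in $L^1_{\rm loc}$ to a nonpositive function as $t\to0$, then $\phi\le0$.*

The next theorem is a Kähler analogue of the correspondence in [PT].

**Theorem C.** *(i) Every complete Kähler–Ricci flow on $M\times(0,T)$ converges weakly, as $t\to0$, to a closed positive (1,1)-current with zero Lelong numbers. We call this current its initial trace.*

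*(ii) Suppose that $M$ is Stein and carries a complete Kähler metric with holomorphic sectional curvature at most $-\kappa<0$, as do the ball and the polydisc. Then every complete Kähler–Ricci flow on $M\times(0,T)$ extends to a complete flow on $M\times(0,\infty)$. The initial trace is a bijection from these flows onto the closed positive (1,1)-currents with zero Lelong numbers.*

**Corollary D.** *Let $(C,\omega_C)$ be a Kähler cone with apex $o$, and let $\pi:M\to C$ be a resolution. At most one complete Kähler–Ricci flow on $M\times(0,T)$ converges to $\pi^*\omega_C$ on $M\setminus\pi^{-1}(o)$ as $t\to0$. If the dilations of $C$ lift to $M$, any such flow is a self-similar expanding soliton.*

L. Chen [LC] proved that a flow out of a cone agrees with a given asymptotically conical expander under additional hypotheses on the flow, including curvature bounds.

Section 7 extends uniqueness to the Hermitian setting of [HP1], and shows that it fails for general complete Hermitian metrics. Our theorems concern equation (1) on a fixed complex manifold. We do not prove that a complete Riemannian Ricci flow from a Kähler metric stays Kähler.

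### Method

We follow the scheme of Giesen and Topping [GT]. There, completeness and Yau's Schwarz lemma give a bound between any two flows at positive times. One flow is then slightly rescaled in time, and a maximum principle in the geometry of a complete flow improves the bound to an exact inequality.

Their first step uses the hyperbolic metric as a reference. In [HP1] the reference is the metric $\hat\omega$ of (2), which is combined with the lower bound for scalar curvature. In general no reference metric is available. Our main observation is that *a time average of the competing flow can serve as the reference*. By concavity of $\log\det$, a slightly tilted average gives a barrier that is affine in time, and this leads to a universal estimate of Schwarz type (Proposition 4.3).

The localization in Section 2 is due to Perelman [Pe, Lemma 8.3] and Chen [Ch]; see also [HP1, §2]. We reprove it for semicontinuous functions. Combining time rescaling with convex combinations of potentials is familiar from the compact theory [GLZ].

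## 2. Maximum principles on a complete flow

Write $\Delta=\operatorname{tr}_{\omega}dd^c$ and $\Box=\partial_t-\Delta$. The Riemannian metrics of the flow satisfy $\partial_tg=-\operatorname{Ric}_g$, and $\Delta=\frac12\Delta_g$.

**Lemma 2.1.** *Let $\omega(t)$, $a\le t\le b$, be a complete Kähler–Ricci flow, and let $p\in M$ and $\delta>0$. There is a continuous, compactly supported $\eta:M\times[a,b]\to[0,1]$ with $\eta(p,\cdot)=1$ and the following property. Near each point $P$ with $\eta(P)>0$ there is a smooth $\underline\eta\le\eta$ such that, at $P$,*
$$\underline\eta=\eta,\qquad \Box\underline\eta\le\delta,\qquad|\partial\underline\eta|^2\le\delta\eta.$$

*Proof.* Let $r(x,t)=d_{g(t)}(p,x)$. Fix $t_0$, $L>0$ and $1<\lambda<2$. For $t$ near $t_0$ we have $\lambda^{-2}g(t_0)\le g(t)\le\lambda^2g(t_0)$ on the compact ball $\{r(\cdot,t_0)\le2L\}$. This ball then contains $\{r(\cdot,t)\le L\}$, and on it $r(\cdot,t)$ and $r(\cdot,t_0)$ differ by at most a factor $\lambda$. Hence $r$ is continuous and proper on $M\times[a,b]$.

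Suppose $\ell=r(x_0,t_0)\ge1$. Let $\gamma:[0,\ell]\to M$ be a minimizing unit-speed $g(t_0)$-geodesic from $p$ to $x_0$, and put $\sigma(s)=\min(s,1)$. Extend a small $V\in T_{x_0}M$ along $\gamma$ by parallel transport. Let $\bar r(\exp_{x_0}V,t)$ be the $g(t)$-length of the curve $s\mapsto\exp_{\gamma(s)}(\sigma(s)V(s))$, where $\exp$ refers to $g(t_0)$.

Near $(x_0,t_0)$ the function $\bar r$ is smooth and $\bar r\ge r$. At that point $\bar r=r$ and $|\nabla\bar r|=1$, and the variation formulas for length give
$$\partial_t\bar r=-\frac12\int_0^\ell\operatorname{Ric}_g(\gamma',\gamma')\,ds,\qquad \Delta_g\bar r=2n-1-\int_0^\ell\sigma^2\operatorname{Ric}_g(\gamma',\gamma')\,ds.$$
Therefore
$$2\,\Box\bar r=-(2n-1)-\int_0^1(1-s^2)\operatorname{Ric}_g(\gamma',\gamma')\,ds\ge-C,$$
where $C$ depends only on the flow on the compact set $\{r\le1\}$.

Choose a smooth nonincreasing $\xi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $\xi'^2\le C\xi$. For large $L$ take $\eta=\xi(r/L)$. Take $\underline\eta=1$ if $r(P)<L$, and $\underline\eta=\xi(\bar r/L)$ otherwise. ∎

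Let $f:M\times[a,b]\to[-\infty,\infty)$ be upper semicontinuous. A smooth function $q$ *touches* $f$ at $P=(x,t)$, where $t>a$, if $q(P)=f(P)$ and $q\ge f$ near $P$ in $M\times[a,t]$. We write $\Box f\le H$ at $P$ if $\Box q(P)\le H$ for every such $q$. For smooth $f$ this follows from the classical inequality.

**Lemma 2.2.** *Let $\omega(t)$, $a\le t\le b$, be a complete Kähler–Ricci flow, and let $f$ be upper semicontinuous.*

*(i) Let $c>0$ and $\Lambda\ge0$. If $\Box f\le-cf^2$ wherever $f>\Lambda$, then $f(\cdot,b)\le\max\{\Lambda,\frac1{c(b-a)}\}$.*

*(ii) If $f$ is bounded above, $\Box f\le0$ and $f(\cdot,a)\le0$, then $f\le0$.*

*Proof.* Fix $p$ and $\delta$, and take $\eta$ from Lemma 2.1.

(i) The function $(t-a)\eta\max(f,0)$ attains its maximum $G$ at a point $P$, and we may assume $G>0$. If $f(P)\le\Lambda$, then $G\le(b-a)\Lambda$. Otherwise we use that $q=G/((t-a)\underline\eta)$ touches $f$ at $P$. At that point,
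$$-cq^2\ge\Box q=-q\Big(\frac1{t-a}+\frac{\Box\underline\eta}{\eta}+\frac{2|\partial\underline\eta|^2}{\eta^2}\Big)\ge-q\Big(\frac1{t-a}+\frac{3\delta}\eta\Big).$$
So $cG\le1+3\delta(b-a)$. Since $(b-a)f(p,b)\le G$, the claim follows on letting $\delta\to0$.

(ii) Let $f\le K$ with $K>0$. The function $f-K(1-\eta)-2K\delta(t-a)$ is nonpositive where $\eta=0$ or $t=a$. Suppose it has a positive maximum $G$. Then $q=G+K(1-\underline\eta)+2K\delta(t-a)$ touches $f$ at the maximum point, where $\Box q\ge K\delta>0$. This is a contradiction. So $f(p,t)\le2K\delta(t-a)$, and we let $\delta\to0$. ∎

The scalar curvature $R=\operatorname{tr}_\omega\operatorname{Ric}(\omega)=-\partial_t\log\omega^n$ satisfies $\Box R=|\operatorname{Ric}|^2\ge R^2/n$. For a complete flow on $(0,T)$, part (i) gives Chen's estimate $R\ge-n/t$. Hence
$$\log\frac{\omega(r)^n}{\omega(t)^n}\ge n\log\frac rt\qquad(0<r\le t).\tag{3}$$
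Averaging in $r$ gives
$$\frac1{t-s}\int_s^t\log\frac{\omega(r)^n}{\omega(t)^n}\,dr\ge-n\qquad(0\le s<t).\tag{4}$$

## 3. The initial trace

Let $\beta$ be a smooth real (1,1)-form. We call $f$ *$\beta$-psh* if it is locally the sum of a smooth function and a locally integrable plurisubharmonic (psh) function, and $\beta+dd^cf\ge0$ as a current. We use the following standard fact.

**(T)** *If $f$ is $\beta$-psh, $q$ is smooth, $q\ge f$ near $x$ and $q(x)=f(x)$, then $\beta+dd^cq\ge0$ at $x$.*

To see this, let $Q$ be a Hermitian quadratic form in local coordinates with $dd^cQ>\beta$ at $x$. Then $f+Q$ is psh near $x$. Its sub-mean inequality on discs centred at $x$ passes to $q+Q$, so $dd^c(q+Q)\ge0$ at $x$. Now let $dd^cQ\to\beta(x)$.

In local coordinates, write
$$D=\log\det(g_{j\bar k}),\qquad m=\sum_jg_{j\bar j},\qquad \Delta_0=\sum_j\partial_j\partial_{\bar j}.$$
The next lemma is a local mass estimate of the kind used by Herrero and Pierre for fast diffusion.

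**Lemma 3.1.** *Let $\omega(t)$, $0<t\le\tau$, solve (1) on a ball $B\subset\mathbb C^n$, with $D\ge n\log t-C_0$. For $\zeta\in C_c^\infty(B;[0,1])$ put $y(t)=(1+\int\zeta^4m)^{1/2}$. Then, with $C=C(n,C_0,\zeta)$,*
$$\int\zeta^2|D|\le C(1+|\log t|)\,y,\qquad|y'|\le C(1+|\log t|).$$

*Proof.* We have $D\le n\log m\le2n\sqrt m$, so $|D|\le2n\sqrt m+n|\log t|+|C_0|$. Cauchy–Schwarz gives the first inequality. Since $\partial_tm=\Delta_0D$ and $|\Delta_0\zeta^4|\le C\zeta^2$, we have $2y|y'|\le C\int\zeta^2|D|$. This gives the second. ∎

Now let $\omega(t)$, $0<t<T$, be a complete flow. Fix $\tau\in(0,T)$, and set
$$\Omega=\omega(\tau)^n,\qquad\theta_t=\omega(\tau)-(t-\tau)\operatorname{Ric}(\omega(\tau)),\qquad F(\sigma)=\log\frac{\sigma^n}{\Omega}.$$
The form $\theta_t$ is affine in $t$. At each point, $F$ is increasing and concave on positive (1,1)-forms. The arithmetic–geometric mean inequality gives
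$$F(\sigma)-F(\omega)\le n\log\frac{\operatorname{tr}_\omega\sigma}n\le\operatorname{tr}_\omega\sigma-n.\tag{5}$$
The potential $u(t)=\int_\tau^tF(\omega(r))\,dr$ satisfies
$$\omega(t)=\theta_t+dd^cu(t),\qquad\dot u=F(\omega).$$
The following proposition proves Theorem C(i). For $n=1$, compare [TY2, PT].

**Proposition 3.2.** *As $t\to0$, $u(t)$ converges pointwise and in $L^1_{\rm loc}$ to a $\theta_0$-psh function $u_0$ with zero Lelong numbers. Thus $\omega(t)\to\theta_0+dd^cu_0$ as currents. Moreover,*
$$\dot u(t)\le\frac{u(t)-u_0}t+n\qquad(0<t<T).\tag{6}$$

*Proof.* By (3), $\dot u\ge n\log(t/\tau)$ for $t\le\tau$. So $u(t)-n\int_0^t\log(r/\tau)\,dr$ decreases, as $t\downarrow0$, to a function $u_0:M\to[-\infty,\infty)$. Inequality (6) is (4) with $s=0$.

By (3), Lemma 3.1 applies on small coordinate balls. Since $|\log t|$ is integrable, $m(t)$ is bounded in $L^1_{\rm loc}$ for $0<t\le\tau$. By Jensen's inequality,
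$$\exp\Big(\frac1{nt}\int_0^tD\,dr\Big)\le\frac1t\int_0^tm\,dr\ \in L^1_{\rm loc}.$$
But $\int_0^tD\,dr=u(t)-u_0+tD(\tau)$. Hence $e^{-u_0/(nt)}\in L^1_{\rm loc}$ for every $t\in(0,\tau]$.

In particular $u_0\in L^1_{\rm loc}$, and $u(t)\to u_0$ in $L^1_{\rm loc}$ by monotone convergence. Locally, $u_0+C|z|^2$ is a decreasing limit of psh functions, so $u_0$ is $\theta_0$-psh. A positive Lelong number $\nu$ would give $u_0\le\nu\log|z|+C$ in coordinates centred at that point. This contradicts the integrability of $e^{-u_0/(nt)}$ for small $t$. ∎

## 4. Proof of Theorem B

Keep the notation of Section 3, and put $v=u+\phi$. Then
$$\tilde\omega(t):=\theta_t+dd^cv(t)>0,\qquad\dot v\le F(\tilde\omega).$$
As $t\to0$, $v(t)$ converges in $L^1_{\rm loc}$ to a function that is at most $u_0$. We must show that $v\le u$. The operator $\Box$ always refers to $\omega$.

### Time averages

Locally, $v(t)+C|z|^2$ is psh for $t\le\tau$, with $C$ independent of $t$. By the sub-mean inequality, $v(t)$ is locally bounded above, uniformly for $t\le\tau$. The same inequality bounds $\limsup_{t\to0}v(x,t)$ by the mean of $u_0$ over a ball of radius $\varrho$ about $x$, plus $C\varrho^2$. Since $u_0$ is upper semicontinuous,
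$$\limsup_{t\to0}v(x,t)\le u_0(x)\qquad\text{for every }x\in M.\tag{7}$$

For $0<s<T$, the function $\int_0^sv\,dr$ is locally integrable and $(\int_0^s\theta_r\,dr)$-psh. Indeed, locally $v+C|z|^2-C'$ is negative and psh for $r\le s$, so its integrals over $[\delta,s]$ are psh and decrease as $\delta\downarrow0$. Define
$$\bar v(s)=\frac1s\int_0^sv(r)\,dr,\qquad E=\{x:u_0(x)>-\infty,\ \bar v(x,\tau)>-\infty\}.$$
The set $E$ has full measure. Since $s\bar v(s)-\tau\bar v(\tau)$ is smooth, $\bar v$ is upper semicontinuous on $M\times(0,T)$. For $x\in E$, the function $\bar v(x,\cdot)$ is finite and smooth.

Fix $0<\varepsilon<\frac12$ and put $\lambda=1+2\varepsilon$. For $0<t\le s/\lambda$ define
$$W(t,s)=\Big(1-(1+\varepsilon)\frac ts\Big)u_0+\frac ts\Big[(1-\varepsilon)v(s)+2\varepsilon\bar v(s)\Big].$$
All the coefficients are positive. So $W$ is upper semicontinuous, and it is finite exactly over $E$. On $E$ it is affine in $t$:
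$$W(t,s)=u_0+t\,\alpha(s),\qquad\alpha(s)=\frac{(1-\varepsilon)v(s)+2\varepsilon\bar v(s)-(1+\varepsilon)u_0}s.$$

**Lemma 4.1.** *Fix $t$ and $s$. Let $q$ be smooth near $x$, with $q\ge W(t,s)-u(t)$ near $x$ and equality at $x$. Then $x\in E$, the integral $\bar\omega=\frac1s\int_0^s\tilde\omega(x,r)\,dr$ converges, and at $x$*
$$\omega(t)+dd^cq\ge\frac ts\Big[(1-\varepsilon)\tilde\omega(s)+2\varepsilon\bar\omega\Big].\tag{8}$$

*Proof.* Since $q(x)$ is finite, $x\in E$. Write $W=c_0u_0+c_1v(s)+c_2\int_0^sv\,dr$, where
$$c_0=1-(1+\varepsilon)t/s,\qquad c_1=(1-\varepsilon)t/s,\qquad c_2=2\varepsilon t/s^2.$$
Then $c_0+c_1+c_2s=1$ and $c_1s+c_2s^2/2=t$. Because $\theta$ is affine in time,
$$\theta_t=c_0\theta_0+c_1\theta_s+c_2\int_0^s\theta_r\,dr.$$
For $0<\delta<s$, apply (T) to the $(c_0\theta_0+c_2\int_0^\delta\theta_r\,dr)$-psh function $c_0u_0+c_2\int_0^\delta v\,dr$ and the smooth function $q+u(t)-c_1v(s)-c_2\int_\delta^sv\,dr$. This gives, at $x$,
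$$\omega(t)+dd^cq\ge c_1\tilde\omega(s)+c_2\int_\delta^s\tilde\omega(r)\,dr.$$
The last integral increases as $\delta\downarrow0$ and is bounded. So it converges, and (8) follows. ∎

**Lemma 4.2.** *If $x\in E$ and $\bar\omega=\frac1s\int_0^s\tilde\omega(x,r)\,dr$ converges, then at $x$*
$$\alpha(s)\le F(2\bar\omega),\qquad2\,\partial_s\bar v(s)\le F(2\bar\omega).$$

*Proof.* Let $\mu$ be an affine probability density on $[0,s]$, so that $0\le\mu\le2/s$. Integration by parts gives
$$\mu(s)v(s)-\mu(\delta)v(\delta)-\mu'\int_\delta^sv\,dr=\int_\delta^s\mu\dot v\,dr\le\int_\delta^s\mu F(\tilde\omega)\,dr.$$
By (5), $F(\tilde\omega(r))\le\operatorname{tr}_{\omega(\tau)}\tilde\omega(r)$, which is integrable on $(0,s)$. So the right side has a limit in $[-\infty,\infty)$ as $\delta\to0$. Using (7) and then Jensen's inequality, we obtain
$$\mu(s)v(s)-\mu(0)u_0-\mu's\,\bar v(s)\le\int_0^s\mu F(\tilde\omega)\,dr\le F\Big(\int_0^s\mu\,\tilde\omega\,dr\Big)\le F(2\bar\omega).$$
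For $\mu(r)=(1+\varepsilon)/s-2\varepsilon r/s^2$, the left side is $\alpha(s)$. For $\mu(r)=2r/s^2$, it is $2(v(s)-\bar v(s))/s=2\partial_s\bar v(s)$. ∎

### A universal estimate

**Proposition 4.3.** *There is a constant $A=A(n,\varepsilon)$ such that*
$$W(b,\lambda b)-u(b)\le Ab\quad\text{on }M,\qquad\text{for all }0<b<T/\lambda.$$

*Proof.* Choose $A\ge2$ so that
$$Y-\frac{n\varepsilon}4e^{Y/n-1}\le-Y^2\qquad\text{for all }Y\ge A.$$
Fix $s=\lambda b$. On $M\times[b/2,b]$ consider the upper semicontinuous function
$$\psi(t)=W(t,s)-u(t).$$
Suppose that $q$ touches $\psi$ at a point $(x,t)$ where $\psi>Ab$. Then Lemmas 4.1 and 4.2 apply at $x$. At $(x,t)$ put
$$Y=\partial_t\psi+n=\alpha(s)-\dot u+n.$$
Since $q$ touches $\psi$, we have $\partial_tq\le Y-n$. By (6),
$$Y\ge\alpha(s)-\frac{u-u_0}t=\frac\psi t\ge\frac\psi b>A.$$
By Lemma 4.2 and (5),
$$Y-n\le F(2\bar\omega)-F(\omega)\le n\log\frac{\operatorname{tr}_\omega(2\bar\omega)}n.$$
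Since $t/s\ge1/(2\lambda)\ge1/4$, taking the trace of (8) gives
$$n+\Delta q\ge\frac\varepsilon4\operatorname{tr}_\omega(2\bar\omega)\ge\frac{n\varepsilon}4e^{Y/n-1}.$$
Combining these inequalities,
$$\Box q\le Y-\frac{n\varepsilon}4e^{Y/n-1}\le-Y^2\le-\frac{\psi^2}{b^2}.$$
Thus $\Box\psi\le-\psi^2/b^2$ wherever $\psi>Ab$. Lemma 2.2(i) on $[b/2,b]$ gives $\psi(b)\le\max\{Ab,2b\}=Ab$. ∎

### Conclusion of the proof

For $0<t<T/\lambda$ put
$$Z(t)=W(t,\lambda t)=\frac1\lambda\Big[\varepsilon u_0+(1-\varepsilon)v(\lambda t)+2\varepsilon\bar v(\lambda t)\Big].$$
We claim that $\Box(Z-u)\le n\log\lambda$.

Let $q$ touch $Z-u$ at $(x,t)$. Put $s=\lambda t$ and $\sigma=\omega(t)+dd^cq$ at $x$. By Lemma 4.1,
$$(1-\varepsilon)\tilde\omega(s)+2\varepsilon\bar\omega\le\lambda\sigma.$$
By Lemma 4.2 and the concavity of $F$,
$$\partial_tZ=(1-\varepsilon)\dot v(s)+2\varepsilon\,\partial_s\bar v(s)\le(1-\varepsilon)F(\tilde\omega(s))+\varepsilon F(2\bar\omega)\le F(\sigma)+n\log\lambda.$$
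Now (5) gives
$$\partial_tq\le\partial_tZ-\dot u\le F(\sigma)-F(\omega)+n\log\lambda\le\Delta q+n\log\lambda,$$
which proves the claim.

Let $0<a<b<T/\lambda$ and $f=Z-u-nt\log\lambda-Aa$. By Proposition 4.3, $f$ is bounded above on $M\times[a,b]$ and $f(\cdot,a)\le0$. By the claim, $\Box f\le0$. So Lemma 2.2(ii) gives $f\le0$. Letting $a\to0$, we obtain
$$Z(b)\le u(b)+nb\log\lambda.$$
The constant $A$ no longer appears, so we may let $\varepsilon\to0$. This gives $v(b)\le u(b)$ on $E$ for every $b<T$. Since $E$ is dense and $u,v$ are continuous, $v\le u$ everywhere. ∎

## 5. Proofs of Theorem A and Corollary D

*Proof of Theorem A.* Apply Proposition 3.2 to both flows, marking the objects of the second with tildes. The initial traces $S$ and $\tilde S$ agree off a proper analytic subset.

Their Lelong numbers vanish, so at every point their masses on balls of radius $\varrho$ are $o(\varrho^{2n-2})$. By the usual density theorem, they give no mass to sets of locally finite $(2n-2)$-dimensional Hausdorff measure. Proper analytic subsets are such sets, so $S=\tilde S$ on $M$.

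Therefore $dd^c(\tilde u_0-u_0)=\theta_0-\tilde\theta_0$. By elliptic regularity, $\tilde u_0-u_0$ agrees almost everywhere with a smooth function $h$. Put
$$\phi=\tilde u-u-h+t\log(\tilde\Omega/\Omega).$$
Then $\partial_t\phi=\log(\tilde\omega^n/\omega^n)$, and $\phi(t)\to0$ in $L^1_{\rm loc}$. By (1), the form $\tilde\omega-\omega-dd^c\phi$ is independent of $t$. It tends weakly to zero as $t\to0$, so it vanishes.

Theorem B gives $\phi\le0$. Exchanging the two flows gives $\phi\ge0$. Hence $\tilde\omega=\omega$. ∎

*Proof of Corollary D.* The first statement is Theorem A. For the second, let $c>0$ and let $\Phi_c$ be the lift of the dilation that multiplies the radius by $c^{-1/2}$. Then $c\,\Phi_c^*\omega(t/c)$ is a complete Kähler–Ricci flow with the same initial limit as $\omega(t)$ off $\pi^{-1}(o)$. By Theorem A, it equals $\omega(t)$ whenever both are defined. ∎

## 6. Proof of Theorem C(ii)

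Let $\chi$ be the given negatively curved metric. Let $S$ be a closed positive (1,1)-current with zero Lelong numbers. By Theorems A and C(i), it suffices to construct a complete flow on $M\times(0,\infty)$ with initial trace $S$. We use exhaustion and the Schwarz lemma; compare [HLT, Le2]. We need four known results.

**(a)** (Lott–Zhang [LZ, Theorem 4.1].) Let $\omega_0$ be a complete Kähler metric of bounded curvature. Suppose that $-\operatorname{Ric}(\omega_0)+dd^cf\ge0$, where $f$ and each of its covariant derivatives are bounded. Then there is a complete Kähler–Ricci flow on $[0,\infty)$ starting at $\omega_0$.

**(b)** (Parabolic Schwarz lemma with Royden's inequality; see [Ro] and [No, Propositions 2.6, 2.7].) Along any Kähler–Ricci flow on an open subset of $M$, we have $\Box\operatorname{tr}_\omega\chi\le-c(\operatorname{tr}_\omega\chi)^2$, where $c=c(n,\kappa)>0$.

**(c)** (Skoda [Sk].) If $w$ is psh with zero Lelong numbers, then $e^{-w}\in L^p_{\rm loc}$ for all $p<\infty$.

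**(d)** (Sherman–Weinkove [SW].) Kähler–Ricci flows on $B\times[a,b]$ that are uniformly equivalent to the Euclidean metric have uniform bounds on all derivatives on compact subsets of $B\times(a,b]$.

**Step 1: approximate data.** Let $\rho\ge0$ be a smooth strictly psh exhaustion of $M$, with regular values $c_j\uparrow\infty$. On $M_j=\{\rho<c_j\}$ put
$$k_j=-\log(1-\rho/c_j),\qquad h_j=dd^ck_j.$$
By Cheng and Yau [CY, §1], $h_j$ is complete and has bounded geometry of every order. Functions and forms that are smooth on $\overline{M_j}$ are bounded with respect to $h_j$, together with all their covariant derivatives.

Embed $M$ as a closed submanifold of $\mathbb C^N$. By the Docquier–Grauert theorem there is a holomorphic retraction $\varpi$ of a neighbourhood onto $M$, which we may take to be a submersion. Convolve $\varpi^*S$ with a radial mollifier, at scales decreasing sufficiently fast to zero, and restrict to $M$. This gives smooth closed forms $S_j\ge0$ defined near $\overline{M_j}$. Set
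$$\omega_j(0)=S_j+h_j.$$
Suppose that $S=dd^cw$, with $w$ psh, near the closure of a coordinate ball $B$. Mollifications of $w\circ\varpi$ decrease to $w\circ\varpi$, and $k_j\downarrow0$. So for large $j$ we have $\omega_j(0)=dd^cw_j$ on $B$, where $w_j$ is smooth and $w_j\downarrow w$.

**Step 2: approximate flows.** Direct computation gives
$$h_j^n=(c_j-\rho)^{-n-1}\big(c_j-\rho+|\partial\rho|^2_{dd^c\rho}\big)(dd^c\rho)^n.$$
Hence $-\operatorname{Ric}(h_j)=(n+1)h_j+\gamma_j$, with $\gamma_j$ smooth on $\overline{M_j}$. Choose $C_j$ with $\gamma_j+C_jdd^c\rho\ge0$. Then (a) applies to $\omega_j(0)$ with $f=C_j\rho-\log(\omega_j(0)^n/h_j^n)$.

We obtain complete flows $\omega_j(t)$ on $M_j\times[0,\infty)$. By (b) and Lemma 2.2(i),
$$\omega_j(t)\ge ct\chi.\tag{9}$$

**Step 3: local estimates.** Work on a ball $B$ as in Step 1, and fix $0<t_0<\tau<\infty$. The estimates below hold on compact subsets of $B$, with constants independent of $j$. Let $D_j$ and $m_j$ be the quantities $D$ and $m$ for $\omega_j$. Put $U_j(t)=w_j+\int_0^tD_j\,dr$, so that $dd^cU_j=\omega_j$.

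By (9), Lemma 3.1 applies uniformly in $j$. The initial local masses are bounded because $\omega_j(0)\to S$. Therefore, for $B'\Subset B$,
$$\|U_j(t)-w_j\|_{L^1(B')}\le Ct(1+|\log t|)\qquad(0<t\le\tau).\tag{10}$$
So the psh functions $U_j(t)$ are bounded in $L^1_{\rm loc}$, and hence locally bounded above. By (4),
$$D_j(t)\le n+\frac{U_j(t)-U_j(s)}{t-s}\qquad(0\le s<t).\tag{11}$$
Take $s=0$ and use $w_j\ge w$. This gives $e^{D_j(t)}\le Ce^{-w/t_0}$ for $t\in[t_0,\tau]$.

On this time interval (9) bounds the eigenvalues of $\omega_j$ from below, so $m_j\le Ce^{D_j}$. By (c), $\Delta_0U_j(t)=m_j(t)$ is bounded in $L^p_{\rm loc}$ for every $p$. Interior elliptic estimates now show that $U_j(t)$ is locally bounded, uniformly for $t\in[t_0,\tau]$.

Taking $s=t/2$ in (11) then bounds $D_j$, and hence $m_j$, from above for $t\in[2t_0,\tau]$. Together with (9), this shows that the $\omega_j$ are uniformly equivalent to $\chi$ on each compact subset of $M\times(0,\infty)$.

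**Step 4: the limit.** By (d), a subsequence converges locally smoothly to a Kähler–Ricci flow $\omega$ on $M\times(0,\infty)$. It is complete by (9). For a test form $\beta$ supported in $B$, estimate (10) gives in the limit
$$|\langle\omega(t)-S,\beta\rangle|\le C_\beta\,t(1+|\log t|)\qquad(0<t\le\tau).$$
So the initial trace of $\omega$ is $S$. ∎

## 7. Hermitian metrics

For Hermitian metrics, (1) is the Chern–Ricci flow. The following proposition removes the hypotheses (2) from [HP1, Theorem 1.1] in its original setting.

**Proposition 7.1.** *Let $\omega$ and $\tilde\omega$ be complete Chern–Ricci flows on $M\times(0,T)$ that are Kähler outside a compact set. If $\omega(t)-\tilde\omega(t)\to0$ as currents on $M$, then $\omega=\tilde\omega$.*

*Proof.* Since $d\omega(t)$ is independent of $t$, the flow is Kähler outside a fixed compact set $K$. In the proof of Lemma 2.1, choose $r_0$ with $K\times[a,b]\subset\{r\le r_0\}$, and take $L>r_0$.

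Where $r\ge L$ we still have $\Delta=\frac12\Delta_g$. The tensor $\partial_tg+\operatorname{Ric}_g$ is bounded, and it vanishes at $\gamma(s)$ for $s>r_0$. So it changes $\partial_t\bar r$ by a uniformly bounded amount, and Lemma 2.1 still holds.

The identity $\Box R=|\operatorname{Ric}|^2$ for the Chern scalar curvature follows directly from (1). The rest of Sections 2–4 and the last two paragraphs of the proof of Theorem A do not use $d\omega=0$. ∎

Some condition on the torsion is necessary.

**Example 7.2.** Let $M=\{z\in\mathbb C^2:0<x<1\}$, where $x=\operatorname{Re}z_1$, and put $\delta=\min(x,1-x)$. Let $a(x)>0$ be smooth and equal to $(\delta\log\delta)^{-2}$ near the ends of $(0,1)$. For a function $v(x,t)$ consider
$$\omega=ae^{v}\,i\,dz_1\wedge d\bar z_1+a^{-1}\,i\,dz_2\wedge d\bar z_2.$$
The integral $\int\sqrt a\,dx$ diverges at both ends, so $\omega$ is complete whenever $v$ is bounded. Equation (1) becomes
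$$4ae^vv_t=v_{xx},$$
which has the solution $v=0$.

To construct a second solution, solve this equation on $[1/j,1-1/j]$ with zero initial data and boundary values $e^{-1/t}$. The solutions satisfy $0\le v_j\le1$ and extend smoothly by zero to $t<0$.

Since $\int\delta a\,dx<\infty$, there is a function $G\ge0$ with $G''=-a$ that tends to zero at both ends. The function $e^{-1/t}-4eG$ is a subsolution for the linear operator $4ae^{v_j}\partial_t-\partial_x^2$. Hence $v_j\ge e^{-1/t}-4eG$.

By interior parabolic estimates, a subsequence converges to a smooth bounded solution $v$ that vanishes for $t\le0$. For every $t>0$ it is positive near the ends. So there are two distinct complete Chern–Ricci flows with the same smooth complete initial metric.
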